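# Semidefinite Programming in Less Space and Lower Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves width-bounded semidefinite programs of bit length $n$ to any constant accuracy in $O(\log^{4/3} n\cdot\log\log n)$ bits of space. This improves on the $O(\log^2 n)$ bound given by matrix multiplicative weights, and requires no sparsity, rank or commutativity assumption. The algorithm combines a derandomized self-reduction to small samples of constraints with the interpolation technique of Cook and Mertz. The same self-reduction gives polynomial-size circuits of depth $O(\log^{3/2} n\cdot \log\log n)$. We also obtain subquadratic-space algorithms for refereed games between a classical and a quantum player.

## 1 Introduction

This paper concerns the working memory needed to approximately solve a semidefinite program (SDP). We use the standard width-bounded form of the problem. Given symmetric matrices of norm at most $1$, we must find a convex combination whose largest eigenvalue is within $\epsilon$ of the minimum, together with a dual solution certifying this. The input has $n$ bits and is read-only, and space is measured in bits. Since exact linear programming is already P-hard [DLR79], we mainly think of $\epsilon$ as a constant.

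Small-space algorithms for this problem come from the matrix multiplicative weights method [TRW05, AK07], which also underlies the PSPACE upper bounds for quantum proof systems [JW09, JJUW11, GW13]. The method takes $\Theta(\log n)$ iterations. One can either record the constraint chosen in each iteration or recompute each iterate from its predecessor on demand. Both options spend at least order $\log n$ bits per iteration, and the first gives $O(\log^2 n)$ space. We know of no better published bound, which leaves the following question.

> *Can width-bounded SDPs be solved to constant accuracy in $o(\log^2 n)$ space?*

We show that they can, with exponent $4/3$ in place of $2$. Our methods also yield the following results.

- **Lower depth.** Running the iterations in sequence, with repeated squaring for the matrix exponentials, takes circuit depth $O(\log^2 n\log\log n)$. We reduce this to $O(\log^{3/2}n\log\log n)$ while keeping the size polynomial.
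- **Refereed games.** Consider a one-turn game with one classical message, one quantum message, and a referee acting on $\kappa$ qubits. We approximate its value in space $O(\kappa^{4/3}\log \kappa)$, where matrix multiplicative weights uses $O(\kappa^2)$.

### 1.1 Problem setup

The input is an explicit list of symmetric matrices $A_1,\dots,A_m\in\mathbb Q^{d\times d}$ with $\|A_j\|\le1$. Its bit length is $n$, so $m,d\le n$. Let $\Delta^m$ be the probability simplex. Let $\mathcal D^d$ be the set of real *density matrices*, that is, positive semidefinite matrices of trace $1$. We consider

$$\min_{y\in\Delta^m}\lambda_{\max}\Big(\sum_j y_jA_j\Big)=\max_{X\in\mathcal D^d}\ \min_{j\in[m]}\ \langle A_j,X\rangle. \tag{1}$$

**Definition 1.** A pair $(y,X)\in\Delta^m\times\mathcal D^d$ is an *$\epsilon$-solution* of (1) if
$$\lambda_{\max}\Big(\sum_j y_jA_j\Big)\le\min_j\langle A_j,X\rangle+\epsilon .$$

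### 1.2 Our results

Our main theorem bounds the space complexity of (1).

**Theorem 1 (Space).** *There is a deterministic algorithm which, given an instance of (1) and $\epsilon\in(0,1)$, outputs an $\epsilon$-solution using $O(\epsilon^{-5}\log^{4/3}n\cdot\log\log n)$ bits of space.*

We have not optimized the dependence on $\epsilon$. For constant $\epsilon$, the algorithm of Theorem 1 runs in quasipolynomial time. A simpler version does polynomial work and has small depth.

**Theorem 2 (Depth).** *For every fixed $\epsilon>0$, an $\epsilon$-solution of (1) can be computed by logspace-uniform Boolean circuits of fan-in two, polynomial size, and depth $O(\log^{3/2}n\cdot\log\log n)$.*

Section 5 derives the corresponding space bounds for trace-bounded SDPs in standard form and for refereed games. We do not determine whether $O(\log n)$ space suffices for (1). Our results also do not cover games in which both players choose density matrices.

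### 1.3 Our techniques

**Extensions and certificates.** After shifting the matrices, it suffices to approximately compare the value of (1) with zero. Matrix multiplicative weights does this by growing a word $w$ of constraint indices. The word implicitly represents a *Gibbs state*, proportional to $\exp(\delta\sum_tA_{w_t})$ for a step size $\delta$. Each step appends a constraint with nonpositive payoff against the current state. If there is no such constraint, the state is a dual certificate. If the word reaches length $\Theta(\log n)$, it is a primal solution.

**Averaging certificates over samples.** We try to take $b$ steps at once using a weighted sample of only $2^{O(b)}$ constraints, so that each step has an $O(b)$-bit name. If this fails, we get a certificate for the sample. The sample is only pairwise independent and the certificate depends on it, so a union bound over certificates is unavailable.

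We instead show that the *average* of the certificates, over all seeds of the sampler, is good against every moderate reweighting of the full constraint list. This allows a multiplicative weights step of size $b$ on the constraints. Each round therefore advances either the word or the weights by $b$ steps, and $O(\log n/b)$ rounds suffice. Taking $b\approx\sqrt{\log n}$ gives Theorem 2.

**Sharing memory between rounds.** To go further, we take $b\approx\log^{2/3}n$ and solve each sampled problem by a second application of the same reduction. There are now about $\log^{1/3}n$ outer rounds. Each manipulates words of about $b^2=\log^{4/3}n$ bits, which is too much to store once per round.

However, the payoffs are ratios of low-degree polynomials in these bits, and the polynomials can be evaluated in small space at arbitrary small integer points. The technique of Cook and Mertz [CM24] then lets all rounds share one array of about $b^2$ registers. Each outer round needs only $O(\log n\log\log n)$ further bits, which gives Theorem 1.

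### 1.4 Previous work

**Parallel and small-space SDP solvers.** Jain and Watrous [JW09] approximate zero-sum quantum games, which generalize (1), in depth polynomial in $\log n$ and $1/\epsilon$. Related solvers appear in [JJUW11, GW13, MY23]. These works aim at polylogarithmic bounds in the size of the SDP and do not optimize the exponent. Ghosh and Watrous [GhW20] use sparse classical strategies to place one-turn games with a classical player in $\exists\cdot\mathrm{PP}$. Our base procedure is the usual violated-constraint form of matrix multiplicative weights; see for instance [BKLLSW19].

**Implicit iterates.** Several fast first-order methods avoid storing their iterates, using instead a number of words at least linear in the dimension [DYCTU21, YTFUC21]. We represent an exponential-weights iterate by the parameters of its exponent and recompute its entries when needed. Assadi, Jambulapati, Jin, Sidford and Tian [AJJST22] use this device for box-simplex games in the streaming model.

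**Sampling constraints.** Solving a weighted sample of constraints and then reweighting goes back to Clarkson [Cla95]. In parallel boosting, Lyu, Wu and Yang [LWY24] and da Cunha, Høgsgaard and Larsen [CHL24] take many boosting steps from one batch of samples. The latter work controls the drift of the distribution by the Gibbs variational principle, and our Lemma 3 is a standard matrix inequality of the same kind. What we add is Lemma 4, which works for noncommuting constraints and needs only pairwise independence.

**Reusing space.** Computing with registers that already hold other data originates with [BC92] and was developed in [BCKLS14]. Cook and Mertz [CM24] used it to solve Tree Evaluation in space $O(\log n\log\log n)$. Our Lemma 5 is their technique, in the univariate interpolation form given by Goldreich [Gol24], carried out over the integers.

## 2 Preliminaries

**General notation.** We write $[K]=\{1,\dots,K\}$ and identify $[2^k]$ with $\{0,1\}^k$. Lists may contain repetitions. For words $w,u$, we write $wu$ for their concatenation and $u_{<t}$ for the first $t-1$ letters of $u$. For a list $J$ of length $K$ and a word or list $u$ over $[K]$, we let $J(u)=(J_{u_1},J_{u_2},\dots)$.

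**Matrices.** We use $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm, and set $\langle A,B\rangle=\operatorname{Tr}(AB)$. We need two standard facts about symmetric matrices [Bha97, Car10].

- The Golden–Thompson inequality states that $\operatorname{Tr}e^{A+B}\le\langle e^A,e^B\rangle$.
- The function $F(H)=\ln\operatorname{Tr}e^H$ is convex with gradient $e^H/\operatorname{Tr}e^H$. In particular, $|F(H+V)-F(H)|\le\|V\|$.

**Computation model.** Machines have a read-only input and a write-only output, and only the work tape is charged. Iterated addition, iterated multiplication and division of integers have logspace-uniform circuits of logarithmic depth, and so can be done in logarithmic space [CDL01, HAB02]. All our arithmetic is exact, apart from explicitly stated roundings.

**Pairwise independence.** For all $k,k'\ge1$ there is a family of maps $h_z:\{0,1\}^{k'}\to\{0,1\}^{k}$, with seeds $z$ of $O(k+k')$ bits, whose values are uniform and pairwise independent when $z$ is uniform. We use affine maps over $\mathbb F_2$ with a Toeplitz matrix, which can be evaluated in logarithmic depth.

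**Normalized instances.** Let $L=\lceil\log_2n\rceil$, and let $\delta\le\frac14$ be the reciprocal of a power of two. An instance is *normalized* if $m=2^L$, $d\le2^L$, $\|A_j\|\le1$, and all entries are multiples of $\delta2^{-L}$. Until the proof of Theorem 1, we fix a normalized instance and an integer $T\ge L/\delta^2$.

**Gibbs states.** For a word $w$ over $[m]$, let
$$A[w]=\sum_{t=1}^{|w|}A_{w_t},\qquad \rho(w)=\frac{e^{\delta A[w]}}{\operatorname{Tr}e^{\delta A[w]}}.$$
Define $\tilde\rho(w)$ in the same way, but with the exponential replaced by its Taylor polynomial of degree $q=10T$. Let $g(w,j)$ be $\langle A_j,\tilde\rho(w)\rangle$ rounded to the nearest multiple of $\delta$, with ties rounded up. The following routine estimate is proved in Appendix A.

**Lemma 1.** *If $|w|\le T$, then $\tilde\rho(w)\in\mathcal D^d$ and $\|\tilde\rho(w)-\rho(w)\|_1\le\delta/2$. Hence $|g(w,j)|\le1$ and $|g(w,j)-\langle A_j,\rho(w)\rangle|\le\delta$.*

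## 3 A self-reduction for semidefinite programs

This section gives our algorithm without regard to memory. Section 3.1 defines the task being solved, Section 3.2 proves the sampling lemma, and Section 3.3 uses it to reduce long tasks to short ones.

### 3.1 Extensions and certificates

**Definition 2.** A *task* $(w,J,b)$ consists of a word $w$ over $[m]$, a list $J\in[m]^K$ with $K\ge2$ a power of two, and an integer $b\ge1$ with $|w|+b\le T$.

- An *extension* is a word $u\in[K]^b$ such that $g(wJ(u_{<t}),J_{u_t})\le0$ for all $t\in[b]$.
- A *$\gamma$-certificate* is a nonempty list $U$ of words over $[K]$, each of length less than $b$, such that
$$X_U:=\frac1{|U|}\sum_{u\in U}\rho(wJ(u))\quad\text{satisfies}\quad\langle A_{J_i},X_U\rangle\ge-\gamma\ \text{ for all } i\in[K].$$

A *solver with error $\gamma$* is a deterministic procedure that returns an extension or a $\gamma$-certificate. For a given solver, the number of words in its certificates must depend only on $K$ and $b$.

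The basic solver, $\mathsf{Greedy}$, starts from the empty word $u$ and repeatedly appends the first $i\in[K]$ with $g(wJ(u),J_i)\le0$. If it reaches length $b$, it returns the extension $u$. If it gets stuck, it returns the one-element list $(u)$. By Lemma 1, $\mathsf{Greedy}$ has error $\delta$.

The *full task* has $w$ empty, $J=(1,\dots,m)$ and $b=T$. Its extensions are primal solutions, by the usual analysis of matrix multiplicative weights.

**Lemma 2.** *If $u$ is an extension for the full task, then $\lambda_{\max}(A[u]/T)\le3\delta$.*

*Proof.* Lemma 1 gives $\langle A_{u_t},\rho(u_{<t})\rangle\le\delta$. By Golden–Thompson and the bound $e^x\le1+x+x^2$ for $|x|\le1$, appending $u_t$ multiplies $\operatorname{Tr}e^{\delta A[u_{<t}]}$ by at most
$$\langle\rho(u_{<t}),e^{\delta A_{u_t}}\rangle\le1+2\delta^2 .$$
Thus $\delta\lambda_{\max}(A[u])\le F(\delta A[u])\le\ln d+2\delta^2T\le3\delta^2T$. ∎

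### 3.2 Averaging certificates

We first show that the starting state controls every state reachable in $b$ steps.

**Lemma 3.** *Let $X$ be a convex combination of states $\rho(wu)$, where each $u$ is a word over $[m]$ of length at most $b$. Then for every symmetric $N$,*
$$\langle N,X\rangle\le2\delta+\frac1b\ln\langle\rho(w),e^{bN}\rangle.$$

*Proof.* By linearity we may assume $X=\rho(wu)$. Let $H=\delta A[w]$ and $V=\delta A[u]$, so $\|V\|\le\delta b$. We apply convexity of $F$, then its Lipschitz bound, then Golden–Thompson:
$$\begin{aligned}b\langle N,X\rangle&\le F(H+V+bN)-F(H+V)\\&\le F(H+bN)-F(H)+2\delta b\\&\le\ln\langle\rho(w),e^{bN}\rangle+2\delta b.\qquad∎\end{aligned}$$

In the next lemma, the matrix $X$ may depend arbitrarily on the sample.

**Lemma 4 (Averaging).** *Let $b\ge1/\delta$ be an integer, $\gamma\ge0$, $Q=2^{9b}$ and $\Gamma=2\cdot4^b$. Fix a word $w$, symmetric matrices $C_1,\dots,C_K$ of norm at most $1$, and $\tilde p\in\Delta^K$. On a finite probability space, let $i_1,\dots,i_Q$ be pairwise independent with law $\tilde p$. Let $X$ be a random matrix which always has the form in Lemma 3 and always satisfies $\langle C_{i_x},X\rangle\ge-\gamma$ for all $x\in[Q]$.*

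*Then for every $y\in\Delta^K$ with $y\le\Gamma\tilde p$ entrywise,*
$$\sum_i y_i\langle C_i,\mathbb EX\rangle\ge-\gamma-5\delta.$$

*Proof.* Since $b\ge1/\delta\ge4$, we have $32\le4^b$, $\delta^{-3}\le b^3\le4^b$ and $e^{2b}\le8^b$. Multiplying these gives
$$\frac{16\Gamma}Q=32\cdot2^{-7b}\le\delta^3e^{-2b}. \tag{2}$$

Let $C=\sum_iy_iC_i$, and let $r_i=y_i/\tilde p_i$ on the support of $\tilde p$. Define
$$\sigma=\frac1Q\sum_{x=1}^Qr_{i_x},\qquad M=\frac1Q\sum_{x=1}^Qr_{i_x}(C_{i_x}-C).$$
We have $\mathbb Er_{i_x}=1$ and $\mathbb Er_{i_x}^2=\sum_iy_ir_i\le\Gamma$. Each summand of $M$ has mean zero, and $\|C_i-C\|\le2$. Pairwise independence therefore gives
$$\operatorname{Var}\sigma\le\frac\Gamma Q,\qquad\mathbb EM^2\preceq\frac{4\Gamma}QI.$$

Set $N=M/\sigma$ if $\sigma\ge\frac12$, and $N=0$ otherwise. In the first case $C+N$ is a convex combination of the sampled matrices $C_{i_x}$, so $\langle C+N,X\rangle\ge-\gamma$. In the second case $\langle C+N,X\rangle\ge-1$. By Chebyshev's inequality and (2), the second case has probability at most $4\Gamma/Q\le\delta$. Hence
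$$\langle C,\mathbb EX\rangle\ge-\gamma-\delta-\mathbb E\langle N,X\rangle. \tag{3}$$

It remains to bound the last term. We always have $\|N\|\le2$ and $N^2\preceq4M^2$, so (2) gives $\mathbb EN^2\preceq\delta^3e^{-2b}I$. For $|x|\le2$, considering $x\le\delta$ and $x>\delta$ separately shows that
$$e^{bx}\le e^{\delta b}+e^{2b}\delta^{-2}x^2 .$$
Applying this to the eigenvalues of $N$, and using $\delta b\ge1$, we get
$$\mathbb E\langle\rho(w),e^{bN}\rangle\le e^{\delta b}+\delta\le e^{2\delta b}.$$
Lemma 3 and Jensen's inequality now give $\mathbb E\langle N,X\rangle\le4\delta$. Substituting into (3) proves the lemma. ∎

### 3.3 From short tasks to long tasks

Algorithm 1 solves a task of length $B$ using a solver for tasks of length $b$ on lists of length $2^{9b}$.

---

**Algorithm 1:** $\mathsf{Amplify}_{b,\mathsf{Solve}}(w,J,B)$

**Input:** A task $(w,J,B)$ with $|J|=K=2^k$, where $b\ge1/\delta$ and $b$ divides $B$.

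Set $v\gets$ the empty word, $c\gets0\in\mathbb Z^K$, $U\gets$ the empty list, and $\nu\gets\lceil k/(\delta b)\rceil$. Then repeat the following *round*.

1. Let $p_i=2^{-c_i}/\sum_{i'}2^{-c_{i'}}$. Form $\pi\in[K]^{2K}$ by listing each $i$ in order $\lceil Kp_i\rceil$ times and padding with $1$s.
2. For each seed $z$ of the family $h_z:[2^{9b}]\to[2K]$, let $S_z=(\pi_{h_z(x)})_{x\in[2^{9b}]}$ and run $\mathsf{Solve}(wJ(v),J(S_z),b)$.
3. If some call returned an extension, take the first such $z$ and its extension $u$. Set $v\gets vS_z(u)$. If $|v|=B$, return $v$.
4. If no call returned an extension, let $U_z$ be the certificate for seed $z$. Let $U'$ list the words $vS_z(u)$ over all $z$ and all $u\in U_z$. Append $U'$ to $U$, and for each $i\in[K]$ increase $c_i$ by
$$s_i=\Big\lceil\frac b{|U'|}\sum_{u\in U'}g(wJ(u),J_i)\Big\rceil .$$
If this step has now been executed $\nu$ times, return $U$.

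---

**Proposition 1.** *If $\mathsf{Solve}$ has error $\gamma$, then $\mathsf{Amplify}_{b,\mathsf{Solve}}$ is a solver with error $\gamma+9\delta$. It uses at most $B/b+\lceil k/(\delta b)\rceil$ rounds.*

*Proof.* Step 1 is well defined because $\sum_i\lceil Kp_i\rceil\le2K$. The calls in Step 2 are on valid tasks because $|v|\le B-b$. The bound on the number of rounds is immediate.

By induction, $g(wJ(v_{<t}),J_{v_t})\le0$ for every $t\le|v|$. So a word returned in Step 3 is an extension. All the lists $U'$ have the same length, determined by $K$, $b$ and $\mathsf{Solve}$. So the requirement on the size of certificates holds.

Consider one execution of Step 4, and write $C_i=A_{J_i}$. Let $X_z$ be the state associated with the certificate $U_z$ for its own task. The $U_z$ have equal sizes, so $X_{U'}=\mathbb E_zX_z$ for uniform $z$. By Lemma 1 and $\delta b\ge1$, we have $|s_i|\le b$ and
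$$\langle C_i,X_{U'}\rangle-\delta\le\frac{s_i}b\le\langle C_i,X_{U'}\rangle+2\delta. \tag{4}$$

Define
$$W=\sum_i2^{-c_i},\qquad W'=\sum_i2^{-c_i-s_i},\qquad y_i=\frac{2^{-c_i-s_i}}{W'},$$
where $c$ denotes the vector before the update. Since $|s_i|\le b$, we have $y\le4^bp$. The entries of $S_z$ are pairwise independent, with a common law $\tilde p\ge p/2$. Thus $y\le2\cdot4^b\tilde p$.

The vector $y$ is determined by the whole family $(U_z)_z$, so it does not depend on the random choice of $z$. Lemma 4 therefore applies, with base word $wJ(v)$. Together with (4), it gives $\sum_iy_is_i\ge-b(\gamma+6\delta)$. By Jensen's inequality,
$$\frac W{W'}=\sum_iy_i2^{s_i}\ge2^{-b(\gamma+6\delta)}.$$

Initially $W=2^k$, and only Step 4 changes it. After $\nu$ executions, every $i$ therefore satisfies
$$c_i\ge-k-\nu b(\gamma+6\delta).$$
On the other hand, $X_U$ is the average of the $\nu$ states $X_{U'}$. Summing (4) gives $c_i\le\nu b(\langle C_i,X_U\rangle+2\delta)$. We conclude that
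$$\langle C_i,X_U\rangle\ge-\gamma-8\delta-\frac k{\nu b}\ge-\gamma-9\delta.\qquad∎$$

## 4 Semidefinite programs in low space

We now prove Theorem 1. Throughout this section, let
$$a=\lceil L^{1/3}\rceil/\delta,\qquad T=a^3,$$
so that $a\ge1/\delta$ and $L\le\delta^3a^3$. We apply the self-reduction twice:
$$\mathsf{Inner}=\mathsf{Amplify}_{a,\mathsf{Greedy}},\qquad\mathsf{Outer}=\mathsf{Amplify}_{a^2,\mathsf{Inner}}.$$
We run $\mathsf{Outer}$ on the full task. It calls $\mathsf{Inner}$ on tasks of length $a^2$, with lists of length $2^{9a^2}$. By Proposition 1:

- $\mathsf{Inner}$ has error $10\delta$ and uses at most $a+9a/\delta$ rounds.
- $\mathsf{Outer}$ has error $19\delta$ and uses at most $2a$ rounds.

Section 4.1 sets up the accounting of memory. Section 4.2 implements the evaluations of $g$ made by $\mathsf{Inner}$, and Section 4.3 assembles the algorithm.

### 4.1 Computing with shared registers

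Our implementation is a recursive program with one call stack and one global array $\xi$ of $9a^4+1$ integer registers, initially zero. Intermediate strings are never stored. Their symbols are recomputed when needed.

**Definition 3.** A *routine* for a string takes a position and returns the symbol at that position, or an end marker. It may read the frames of its callers. It must work whatever the registers contain, and must restore them before returning. The string has *cost at most $s$* if it has a routine that adds at most $s$ bits to the stack, including all subcalls.

The registers are charged separately. We check in Section 4.3 that they always hold integers between $0$ and $O(a^8)$, and all cost bounds refer to such contents. Our routines come from a fixed finite set of procedures, with round numbers kept in their frames, so the implementation is uniform.

We repeatedly use the standard *composition rule*. Suppose a machine uses space $s'$ and reads a constant number of strings, each of cost at most $s$ and length $2^{O(s')}$. Then its output has cost at most $s+O(s')$. Indeed, we simulate the machine, keeping its configuration and an output counter in one frame, and call a routine whenever it reads a symbol. The same bound holds for concatenating $2^{O(s')}$ such strings, produced by a common routine with a parameter, by keeping the parameter in the frame.

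The next lemma is the only place where registers are modified. The composition rule would add the two costs in its statement, whereas the lemma takes their maximum.

**Lemma 5 (Interpolation, after [CM24, Gol24]).** *Let $f$ be a homogeneous integer polynomial of degree $D=a^{O(1)}$ in at most $9a^4+1$ variables. Suppose that, when the registers hold $\xi$, the integer $f(\xi)$ has $a^{O(1)}$ bits and cost at most $s_0$. Let $\alpha$ be a $0/1$ vector of cost at most $s_1$ which does not depend on the register contents.*

*Then $f(\alpha)$ has cost at most $\max(s_0,s_1)+O(\log a)$. Apart from changes made inside the two given routines, each register is raised by between $0$ and $D$ during the call.*

*Proof.* Let $\xi$ be the register contents at the start of the call. By homogeneity, $t\mapsto f(\xi+t\alpha)$ is a polynomial of degree at most $D$ whose coefficient of $t^D$ is $f(\alpha)$. Taking its $D$-th finite difference gives
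$$D!\,f(\alpha)=\sum_{t=0}^D(-1)^{D-t}\binom Dt f(\xi+t\alpha). \tag{5}$$

To obtain one bit of $f(\xi+t\alpha)$, proceed as follows.

1. For each coordinate $r$ in turn, call the routine for $\alpha_r$ and add $t\alpha_r$ to register $r$.
2. Call the routine for $f$ at the current register contents, and save the requested bit.
3. For each $r$ in turn, recompute $\alpha_r$ and subtract $t\alpha_r$ from register $r$.

The calls for $\alpha_r$ are valid even though the registers are partly shifted, and Step 3 restores the registers. The three steps run one after another. Besides their subcalls, they need only $O(\log a)$ bits of counters.

So the list $(f(\xi+t\alpha))_{t=0}^D$ has cost at most $\max(s_0,s_1)+O(\log a)$. It has $a^{O(1)}$ bits, and (5) computes $f(\alpha)$ from it in space $O(\log a)$. The registers hold the same $\xi$ each time this computation reads the list, so the composition rule applies. ∎

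### 4.2 Payoffs as low-degree polynomials

**Lemma 6.** *Let $k=9a^2$, and let $(w,J,a^2)$ be a task with $|J|=2^k$. Suppose that $w$, $J$ and the instance have cost at most $s$. Consider a list, of cost at most $s'$, of $2^{O(a^2)}$ queries $(u,i)$, where $i\in[2^k]$ and $u$ is a word over $[2^k]$ of length less than $a^2$.*

*Then the list of answers $g(wJ(u),J_i)$ has cost at most*
$$\max\big(s',\ s+O(a^3\log a)\big)+O(a^2).$$

*Proof.* To answer a query, we store its position in the list, the index $i$, and the length $\ell=|u|$. This takes $O(a^2)$ bits. We do not store $u$.

Introduce a variable $\xi_0$ and variables $\xi_{t,r}$ for $t\in[\ell]$ and $r\in[k]$. There are at most $9a^4+1$ of them. Define the matrix polynomial
$$G(\xi)=\xi_0^kA[w]+\sum_{t=1}^{\ell}\ \sum_{x\in\{0,1\}^k}\Big(\prod_{r:\,x_r=1}\xi_{t,r}\prod_{r:\,x_r=0}(\xi_0-\xi_{t,r})\Big)A_{J_x}.$$
Its entries are homogeneous of degree $k$. Let $\alpha_0=1$, and let $\alpha_{t,r}$ be the $r$-th bit of $u_t$. Then $G(\alpha)=A[wJ(u)]$, and $\alpha$ has cost at most $s'+O(a^2)$.

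For $C\in\{I,A_{J_i}\}$, define
$$f_C(\xi)=\Omega\sum_{r=0}^q\frac{\delta^r}{r!}\,\xi_0^{k(q-r)}\,\langle C,G(\xi)^r\rangle,\qquad\text{where }\Omega=q!\,(2^L/\delta^2)^{q+1}.$$
The factor $\Omega$ clears all denominators. Thus $f_C$ is a homogeneous integer polynomial of degree $D=kq=90a^5$. By the definition of $\tilde\rho$,
$$\langle A_{J_i},\tilde\rho(wJ(u))\rangle=\frac{f_{A_{J_i}}(\alpha)}{f_I(\alpha)}. \tag{6}$$

We next bound the cost of $f_C(\xi)$ at the current register contents. The parameters $k$, $q$, $L$ and $1/\delta$, and the register values, are all $a^{O(1)}$. Hence $f_C(\xi)$ and the entries of $G(\xi)^r$, for $r\le q$, have $a^{O(1)}$ bits.

The matrix $G(\xi)$ can be computed from $\xi$, $w$, $J$ and the instance in space $O(L+a^2)=O(a^3)$. Its powers up to $q$ are obtained in $\lceil\log_2q\rceil=O(\log a)$ stages, each of which doubles the range of available exponents. Each stage takes space $O(a^3)$, as does the final sum.

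Calls to the routines for $w$, $J$ and the instance may use the registers. They restore them, so this computation always reads the same $\xi$. By composition, $f_C(\xi)$ has cost at most $s+O(a^3\log a)$.

Now apply Lemma 5 to both polynomials in (6). Dividing and rounding takes another $O(\log a)$ bits. ∎

### 4.3 Proof of the space bound

**Proposition 2.** *On a normalized instance, the output of $\mathsf{Outer}$ on the full task can be computed in space $O(a^4(\log a+1/\delta))$.*

*Proof.* The *state* of Algorithm 1 consists of $v$, $c$, $U$ and the number of executions of Step 4. Once the algorithm has returned, we regard further rounds as leaving the state unchanged.

**Inner rounds.** Consider a call $\mathsf{Inner}(w,J,a^2)$ for which $w$, $J$ and the instance have cost at most $s$. The call uses these strings only through values $g(wJ(u),J_i)$. It has $2^{O(a^2)}$ seeds, and its states have $2^{O(a^2)}$ bits. We split each round into three stages.

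- **(a)** From the state, compute the samples $S_z$. List all queries $(vS_z(u),i)$, where $z$ is a seed, $u$ is a word over $[2^{9a}]$ of length less than $a$, and $i\in[2^{9a^2}]$.
- **(b)** Answer the queries.
- **(c)** Compute the next state from the current state and the answers.

There are $2^{O(a^2)}$ queries, and they include every value of $g$ needed in Steps 2 and 4. Stage (a) takes space $O(a^2)$. So does stage (c): it runs $\mathsf{Greedy}$ for one seed at a time, storing a word of at most $9a^2$ bits and looking up payoffs among the answers. The rest of the round is arithmetic on strings of length $2^{O(a^2)}$.

Let $\mu_t$ bound the cost of the state after $t$ rounds, with $\mu_0=O(a^2)$. Using Lemma 6 for stage (b), we may take
$$\mu_{t+1}\le\max\big(\mu_t,\ s+O(a^3\log a)\big)+O(a^2).$$
There are $O(a/\delta)$ rounds. The output of $\mathsf{Inner}$ therefore has cost at most
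$$s+O\big(a^3(\log a+1/\delta)\big). \tag{7}$$

**Outer rounds.** The seeds of $\mathsf{Outer}$ have $O(L+a^2)=O(a^3)$ bits, and its states have $2^{O(a^3)}$ bits. Suppose that the current state and the instance have cost at most $s$.

For a seed kept on the stack, the task passed to $\mathsf{Inner}$ has cost at most $s+O(a^3)$. By (7), the concatenation of the results over all seeds has cost at most $s+O(a^3(\log a+1/\delta))$.

The next state can be computed from these results, the current state and the instance in space $O(a^3\log a)$. Here the values of $g$ in Step 4 are computed directly by repeated squaring, without using the registers.

Each outer round thus adds $O(a^3(\log a+1/\delta))$ to the cost. There are at most $2a$ rounds, so the stack never exceeds the claimed bound.

**Registers.** Label each use of Lemma 5 by its outer round and inner round. Its subcalls can reach only uses with a lexicographically smaller label. Indeed, the queries depend only on earlier inner rounds, and the task depends only on earlier outer rounds and the stored seed.

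At any moment, therefore, at most $2a(a+9a/\delta)=O(a^3)$ uses of Lemma 5 are in progress. Each has added between $0$ and $90a^5$ to each register. All registers thus lie between $0$ and $O(a^8)$, as promised, and the array takes $O(a^4\log a)$ bits. ∎

*Proof of Theorem 1.* Let $\delta$ be the largest reciprocal of a power of two with $\delta\le\epsilon/76$.

First consider a normalized instance $(A'_j)$, and run $\mathsf{Outer}$ on its full task. If the result is an extension, let $y$ be the vector of its letter frequencies. If the result is a certificate $U$, let $X$ be the average of $\tilde\rho(u)$ over $u\in U$. By Lemmas 1 and 2, we obtain either
$$y\in\Delta^m\text{ with }\lambda_{\max}\Big(\sum_jy_jA'_j\Big)\le3\delta,\quad\text{or}\quad X\in\mathcal D^d\text{ with }\min_j\langle A'_j,X\rangle\ge-20\delta. \tag{8}$$
Computing $y$ or $X$ from the output of $\mathsf{Outer}$ adds $O(a^3\log a)$ space.

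Now take a general instance. Repeat matrices so that $m=2^L$; the weights of repeated matrices are merged at the end. For each $\tau\in\delta\mathbb Z\cap(-1,1)$, let $A_j^\tau$ be $(A_j-\tau I)/3$ with its entries rounded down to multiples of $\delta2^{-L}$. Since $d\le2^L$, rounding changes each matrix by at most $\delta$ in norm. So $\|A_j^\tau\|\le\frac23+\delta\le1$, and $(A_j^\tau)_j$ is normalized.

Call $\tau$ *high* if we obtain the first alternative of (8) for $(A_j^\tau)_j$, and *low* otherwise. Undoing the rounding and scaling gives
$$\begin{aligned}\lambda_{\max}\Big(\sum_jy_jA_j\Big)&\le\tau+12\delta&&\text{if $\tau$ is high},\\ \min_j\langle A_j,X\rangle&\ge\tau-63\delta&&\text{if $\tau$ is low}.\end{aligned}$$
Declare $\tau=1$ high, with $y$ uniform, and $\tau=-1$ low, with $X=I/d$. The same inequalities hold for these two values.

Let $\tau$ be the least high value, so that $\tau-\delta$ is low. Output the vector $y$ for $\tau$ and the matrix $X$ for $\tau-\delta$. Their gap is at most $76\delta\le\epsilon$.

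The runs for different $\tau$ reuse the same space. By Proposition 2, the total is
$$O\big(a^4(\log a+1/\delta)\big)=O(\epsilon^{-5}\log^{4/3}n\cdot\log\log n).\qquad∎$$

## 5 Further applications

### 5.1 Circuits of lower depth

*Proof of Theorem 2.* Choose the constant $\delta$ as in the proof of Theorem 1. Let $b=\lceil\sqrt L\rceil/\delta$ and $T=b^2$. On a normalized instance, run $\mathsf{Amplify}_{b,\mathsf{Greedy}}$ on the full task. By Proposition 1, it has error $10\delta$ and uses at most $2b$ rounds. In particular, it yields (8).

Split each round into stages (a)–(c) as in Proposition 2. The queries are now all pairs $(vS_z(u),j)$ with $|u|<b$ and $j\in[m]$. There are $2^{O(L+b^2)}=n^{O(1)}$ of them. Stage (a) consists of arithmetic, prefix sums and table lookups, so it has depth $O(L)$. Stage (b) answers all queries in parallel by repeated squaring, in depth $O(L\log q)=O(L\log L)$.

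In stage (c), we find the output of $\mathsf{Greedy}$ by testing all words $u$ of length at most $b$ in parallel. A word is the output exactly when both of the following hold:

- each letter is the first index with nonpositive payoff after the preceding prefix;
- either $|u|=b$, or no index has nonpositive payoff after $u$.

Given the answers, this test and the remaining updates have depth $O(L)$.

All stages are logspace-uniform and have polynomial size. The total depth is $O(bL\log L)=O(L^{3/2}\log L)$. Finally, we handle the constantly many thresholds $\tau$ in parallel. Forming their instances and the final pair $(y,X)$ adds depth $O(L\log L)$. ∎

### 5.2 Semidefinite programs in standard form

**Corollary 1.** *Consider a feasible SDP with rational data of bit length $n$,*
$$\mathrm{OPT}=\max\{\langle C,Z\rangle:\ Z\succeq0,\ \operatorname{Tr}Z\le R,\ \langle A_j,Z\rangle\ge r_j\text{ for all }j\},$$
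*where $\|C\|,\|A_j\|\le1$, $R>0$ and $|r_j|\le R$. Within the space bound of Theorem 1, one can compute $Z\succeq0$ with $\operatorname{Tr}Z\le R$ such that $\langle C,Z\rangle\ge\mathrm{OPT}-\epsilon R$ and $\langle A_j,Z\rangle\ge r_j-\epsilon R$ for all $j$.*

*Proof.* We may assume that $1/\epsilon$ is an integer. For each $\tau\in\frac\epsilon2\mathbb Z\cap[-1,1]$, apply Theorem 1 with accuracy $\epsilon/4$ to the $(d+1)$-dimensional matrices
$$\tfrac12\big((C\oplus0)-\tau I\big)\qquad\text{and}\qquad\tfrac12\big((A_j\oplus0)-(r_j/R)I\big),\quad j\in[m].$$
Accept $\tau$ if the returned $X$ has inner product at least $-\epsilon/4$ with each of these matrices.

Let $Z^*$ be optimal. If $\tau\le\mathrm{OPT}/R$, the density matrix $(Z^*/R)\oplus(1-\operatorname{Tr}Z^*/R)$ shows that the value of (1) is nonnegative, so $\tau$ is accepted. The largest accepted $\tau$ is therefore at least $\mathrm{OPT}/R-\epsilon/2$.

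For this $\tau$, let $Z$ be $R$ times the leading $d\times d$ block of $X$. Then $\langle C,Z\rangle\ge R(\tau-\epsilon/2)$ and $\langle A_j,Z\rangle\ge r_j-\epsilon R/2$, as required. ∎

### 5.3 Refereed games with one classical player

We consider the one-turn games studied in [GhW20]. Simultaneously, Alice sends a random classical string and Bob sends a quantum state. The referee adds qubits in state $|0\rangle$ and applies a circuit $V$ of Hadamard, Toffoli and NOT gates. It then measures one qubit to decide the winner.

**Corollary 2.** *Suppose that $V$ acts on $\kappa$ qubits in total and has $\kappa^{O(1)}$ gates. For every fixed $\epsilon>0$, the value of the game can be approximated within $\epsilon$ in deterministic space $O(\kappa^{4/3}\log\kappa)$.*

*Proof.* Let $\Pi$ project onto the outcome in which Bob wins. Let $A_j$ be the principal submatrix of $V^\top\Pi V$ in which Alice's string is $j$ and the added qubits are zero. Then $0\preceq A_j\preceq I$, and Bob's state $X$ wins against $j$ with probability $\langle A_j,X\rangle$. The $A_j$ are real, so replacing $X$ by its real part changes no payoff. The value of the game is thus the value of (1), for an instance of bit length $2^{O(\kappa)}$.

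Up to a power of two, $V^\top\Pi V$ is a product of $\kappa^{O(1)}$ integer matrices of dimension $2^\kappa$. Multiplying them along a balanced binary tree computes its entries in space $O(\kappa\log\kappa)$. We compose this with Theorem 1 and output $\min_j\langle A_j,X\rangle$ for the returned $X$. ∎

## A Deferred proof from Section 2

*Proof of Lemma 1.* Every eigenvalue $x$ of $\delta A[w]$ lies in $[-T,T]$. Since $r!\ge(r/e)^r$ and $e/10\le1/e$, the Taylor remainder at $x$ has absolute value at most
$$\sum_{r>10T}\Big(\frac{eT}r\Big)^r\le\sum_{r>10T}e^{-r}\le e^{-10T}.$$
The Taylor polynomial at $x$ is therefore within a factor $1\pm\theta$ of $e^x$, where $\theta=e^{-9T}\le\delta/9$. In particular it is positive, so $\tilde\rho(w)$ is a density matrix.

The matrices $\tilde\rho(w)$ and $\rho(w)$ have a common eigenbasis, and corresponding eigenvalues agree within a factor $1\pm3\theta$. Thus $\|\tilde\rho(w)-\rho(w)\|_1\le3\theta\le\delta/2$.

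Finally, rounding changes $\langle A_j,\tilde\rho(w)\rangle$ by at most $\delta/2$. The rounded value stays in $[-1,1]$ because $1/\delta$ is an integer. ∎
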